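\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,a4}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbf C}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bS}{\mathbf S}
\newcommand{\bF}{\mathbf F}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Fb}{\overline{\mathbf F}}
\newcommand{\rB}{\mathrm B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\hs}{\widehat s}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[thm]{Remark}

\title{Flat vector bundles, cyclotomic regulators\\ and arbitrary fibrations}
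\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the $\bC/\bQ$ Riemann-Roch-Grothendieck formula for flat vector bundles from smooth fiber bundles to all fibrations with finitely dominated fibers, and we make it integral. The real part of the formula holds for every such fibration, with $\bR/\bZ$ coefficients, after multiplication by an explicit square-free integer which is best possible. The imaginary part can fail. Up to rational multiples, the numbers by which it fails are exactly the regulators of rings of cyclotomic integers. The proof uses the Farrell-Jones conjecture for linear groups over $\bQ$, Brauer lifting and topological cyclic homology.
\end{abstract}

\section{Introduction}\label{s1}

Let $X$ be a CW complex and $F$ a complex flat vector bundle over $X$, that is, a local system of finite dimensional complex vector spaces. For $k\geq1$, Cheeger and Simons \cite{CS} attach to the integral Newton class $s_k=k!\,\mathrm{ch}_k$ a secondary class
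\[
\hs_k(F)\in H^{2k-1}(X,\bC/\bZ).
\]
Modulo $\bQ$, the sum $\sum_k\hs_k(F)/k!$ is the Cheeger-Chern-Simons character used in \cite{MZ}. Real and imaginary parts will refer to the splitting $\bC/\bZ=\bR/\bZ\oplus\sqrt{-1}\,\bR$.

Let $\pi:M\to B$ be a Hurewicz fibration over a CW complex. We assume only that its fibers $Z$ are finitely dominated, i.e., are homotopy retracts of finite complexes. Let $\tau:\Sigma^\infty B_+\to\Sigma^\infty M_+$ be the Becker-Gottlieb transfer \cite{BG}. If $F$ is a flat bundle over $M$, the groups $H^i(Z,F|_Z)$ form flat bundles over $B$, and we set
\begin{equation}\label{1.1}
\Delta_k(F)=\sum_i(-1)^i\hs_k\big(H^i(Z,F|_Z)\big)-\tau^*\hs_k(F)\ \in H^{2k-1}(B,\bC/\bZ).
\end{equation}
For a smooth bundle of closed manifolds, $\tau^*$ is the map $x\mapsto\int_Ze(TZ)x$.

For such smooth bundles, Bismut and Lott \cite{BL} proved that $\im\Delta_k(F)=0$. The vanishing of $\re\Delta_k(F)$ modulo $\bQ$ is due to Bismut \cite{B} when $TZ$ is oriented, and to Ma and Zhang \cite{MZ} in general. Thus \cite[Theorem 1.1]{MZ} reads
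\begin{equation}\label{1.2}
\Delta_k(F)=0\quad\text{in }H^{2k-1}(B,\bC/\bQ).
\end{equation}
Ho \cite{Ho} refined the real part to the level of differential forms. Dwyer, Weiss and Williams \cite{DWW} proved, again for smooth bundles, an identity in algebraic $K$-theory which implies (\ref{1.2}). For bundles of topological manifolds they proved a weaker factorization theorem (see also \cite{RS}).

In this paper we determine what remains of (\ref{1.2}) when the fibers carry no manifold structure, and we remove the reduction modulo $\bQ$. Let $\sigma_p(k)$ be the sum of the digits of $k$ in base $p$, and put
\begin{equation}\label{1.3}
D_k=\prod_{p\text{ prime},\ \sigma_p(k)\geq p-1}p .
\end{equation}
This integer is even. Its first values are $2,6,2,30,6,42$.

\begin{thm}\label{t1}
For every fibration with finitely dominated fibers, every complex flat vector bundle $F$ over $M$ and every $k\geq1$,
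\begin{equation}\label{1.4}
D_k\re\Delta_k(F)=0\quad\text{in }H^{2k-1}(B,\bR/\bZ).
\end{equation}
No smaller positive integer has this property, even for finite coverings of closed manifolds.
\end{thm}

The imaginary part behaves differently. Let $b_k:K_{2k-1}(\bC)\to\bR$ be the homomorphism defined by $\im\hs_k$. Up to a nonzero factor, it is the Borel regulator, and it is $\log|\cdot|$ when $k=1$. Let $\Lambda_k\subset\bR$ be the $\bQ$-span of the groups $b_k\big(K_{2k-1}(\bZ[\zeta])\big)$, where $\zeta$ runs over the roots of unity.

\begin{thm}\label{t2}
i) For every fibration with finitely dominated fibers and every $F$, the periods of $\im\Delta_k(F)$ on $H_{2k-1}(B,\bZ)$ lie in $\Lambda_k$. Conversely, every element of $\Lambda_k$ has a nonzero integer multiple which is such a period.

ii) If $Z$ is a connected orientable Poincar\'e complex of even dimension, then $\im\Delta_k(F)=0$.

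iii) If $\pi$ is a bundle of compact topological manifolds and $F$ has rank $N$, then $\im\Delta_k(F)=N\im\Delta_k(\bC)$.
\end{thm}

In particular, $D_k\Delta_k(F)=0$ in $H^{2k-1}(B,\bC/\bZ)$ in case ii), and also, by \cite{BL}, for smooth bundles. For a general fibration we locate the periods of $\im\Delta_k(F)$, but we give no local formula for them.

Theorem \ref{t1} comes from an identity without denominators. Let $K(\Qb)$ be the algebraic $K$-theory spectrum of $\Qb\subset\bC$, and let $\iota$ be its involution induced by $V\mapsto\overline V{}^*$.

\begin{thm}\label{t3}
If $B$ is a finite complex and $F$ is a local system of finite dimensional $\Qb$-vector spaces over $M$, then
\begin{equation}\label{1.5}
(1+\iota)\Big(\sum_i(-1)^i\big[H^i(Z,F|_Z)\big]-\tau^*[F]\Big)=0\quad\text{in }K(\Qb)^0(B).
\end{equation}
\end{thm}

For smooth bundles, (\ref{1.5}) holds without the factor $1+\iota$, by \cite{DWW}. In general this factor is needed (Remark \ref{r4}).

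The integer $D_k$ was found by Evens and Kahn \cite{EK}, as the optimal constant in the Riemann-Roch formula for Newton classes of induced representations. See also Fulton and MacPherson \cite{FM} for coverings, and Madsen \cite{Ma} for related infinite loop space arguments. For smooth bundles, (\ref{1.4}) follows from \cite{DWW} and an extension of their result (Proposition \ref{p2}). The main point of Theorem \ref{t1} is that the same constant works for all fibrations.

Our method is as follows. By a theorem of Lind and Malkiewich \cite{LM}, the class to which $1+\iota$ is applied in (\ref{1.5}) comes from the $K$-theory of the spherical group ring of the holonomy group. R\"uping's proof \cite{R} of the Farrell-Jones conjecture for $GL_n(\bQ)$ shows that, rationally, this class depends only on finite cyclic subgroups. Brauer lifting, used as in Quillen's proof of the Adams conjecture \cite{Q}, then replaces the holonomy group by a finite quotient. For finite groups we combine duality with the computation of topological cyclic homology in \cite{BHM}. One cannot simply reduce to line bundles by passing to finite coverings of $M$, because the transfer of general fibrations is not functorial \cite{LMN}.

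Section \ref{s2} expresses $\Delta_k$ in algebraic $K$-theory and explains the constant $D_k$. Section \ref{s3} treats finite holonomy groups. Section \ref{s4} treats general holonomy groups and contains the proofs of the three theorems.

\section{Secondary classes and the transfer}\label{s2}

In this section we split $\Delta_k$ into two terms. One comes from algebraic $K$-theory, and the other is killed by $D_k$. Sections \ref{s2.1} and \ref{s2.2} fix the notation, Section \ref{s2.3} deals with the second term, and Section \ref{s2.4} lists the results in $K$-theory that are used later.

For any subgroup $\Lambda\subset\bC$ we have $H^n(B,\bC/\Lambda)=\mathrm{Hom}(H_n(B,\bZ),\bC/\Lambda)$. We may therefore assume throughout that $B$ is a finite connected complex. As (\ref{1.1}) is additive over the components of $M$, we may also assume that $M$ is connected. Then $\pi_1M$ is finitely generated.

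For a spectrum $E$, put $E^0(B)=[\Sigma^\infty B_+,E]$. A subscript $\bQ$ means tensor product with $\bQ$. An element $x\in E^0(B)$ induces maps $x_*:H_n(B,\bQ)\to(\pi_nE)_\bQ$, and $x$ is torsion if and only if all of them vanish. Our $K$-theory spectra are connective, except where $K_{-1}$ appears.

\subsection{The classes $\hs_k$}\label{s2.1}

A complex vector bundle with connection $(E,\nabla)$ over a manifold has a unique natural differential character $\hs_k(E,\nabla)$ with curvature $k!\,\mathrm{ch}_k(\nabla)$ and characteristic class $s_k(E)$ \cite{CS}. When $\nabla$ is flat, it is a class in $H^{2k-1}(\cdot,\bC/\bZ)$ with Bockstein $\pm s_k(E)$. By naturality this class is defined for flat bundles over any CW complex. By uniqueness, $\hs_k$ is additive in direct sums, and
\begin{equation}\label{2.1}
\hs_k(F^*)=(-1)^k\hs_k(F),\qquad \hs_k(\overline F{}^*)=\overline{\hs_k(F)}.
\end{equation}
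So $\hs_k$ defines a class on $\bZ\times\rB GL(\bC)^+$ and a homomorphism $\hs_k:K(\bC)^0(B)\to H^{2k-1}(B,\bC/\bZ)$. For $x\in K(\bC)^0(B)$ and $c\in H_{2k-1}(B,\bQ)$,
\begin{equation}\label{2.2}
\hs_k\big((1+\iota)x\big)=2\re\hs_k(x),\qquad \langle\im\hs_k(x),c\rangle=b_k(x_*c).
\end{equation}
The first identity follows from (\ref{2.1}). For the second, note that an additive real class of positive degree vanishes on Pontryagin products of classes of positive degree, and that the rational homology of a connected infinite loop space is generated by spherical classes.

\subsection{The defect in algebraic $K$-theory}\label{s2.2}

For a discrete group $\Gamma$, let $A(\Gamma)$ be the $K$-theory spectrum of perfect modules over $\bS[\Gamma]$, where $\bS$ is the sphere spectrum. This is the finitely dominated version of Waldhausen's $A(\rB\Gamma)$, and $A(\Gamma)\to K(\bZ\Gamma)$ is a rational equivalence \cite{W}. There are natural maps
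\[
\Sigma^\infty\rB\Gamma_+\xrightarrow{\ \alpha\ }A(\Gamma)\xrightarrow{\ \tr\ }THH(\bS[\Gamma])=\Sigma^\infty\cL\rB\Gamma_+\xrightarrow{\ \ev\ }\Sigma^\infty\rB\Gamma_+ .
\]
Here $\alpha$ comes from the action of $\Gamma$ on $\bS[\Gamma]$, $\tr$ is the Dennis trace, $\cL$ denotes the free loop space, and $\ev$ is evaluation at the base point of the circle. Put $t=\ev\circ\tr$. Then $t\alpha=1$.

Let $V$ be a representation of $\Gamma$ on a finitely generated free module over a commutative ring $R$. The functor $-\otimes_{\bS[\Gamma]}V$ induces a map $\e_V:A(\Gamma)\to K(R)$ which factors through $K(\bZ\Gamma)$. Set
\begin{equation}\label{2.3}
\delta_V=\e_V\circ(1-\alpha t):A(\Gamma)\to K(R).
\end{equation}
By the additivity theorem, $\e_V$ and $\delta_V$ are additive in short exact sequences of representations, so they are defined for virtual representations. They commute with change of rings, and $\delta_{\phi^*V}=\delta_V\circ\phi_*$ for a homomorphism $\phi:\Gamma'\to\Gamma$.

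Now let $f:M\to\rB\Gamma$ be a map. The suspension spectra of the induced $\Gamma$-coverings of the fibers form a family of perfect modules over $B$. They define the parametrized Euler characteristic $\chi\in A(\Gamma)^0(B)$ of \cite{DWW}. By \cite[Theorem 1.2 and Corollary 1.3]{LM},
\begin{equation}\label{2.4}
t\chi=f\circ\tau .
\end{equation}
If $R$ is a field, then $\e_V\chi$ is the class of the family of chain complexes $C_*(Z,f^*V)$. Applying additivity to their Postnikov filtration and using (\ref{2.4}), we get
\begin{equation}\label{2.5}
\delta_V\chi=\sum_i(-1)^i\big[H_i(Z,f^*V)\big]-\tau^*[f^*V]\quad\text{in }K(R)^0(B).
\end{equation}
Given $F$, we always take $V$ with $f^*V=F^*$. Then $H^i(Z,F|_Z)$ is dual to $H_i(Z,f^*V)$.

\subsection{Coverings and stable maps}\label{s2.3}

For a finite covering $q:Y\to X$ and a complex vector bundle $E$ over $Y$, put
\[
d_k(q,E)=s_k(q_*E)-q_*s_k(E)\in H^{2k}(X,\bZ).
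\]
Suppose that $q$ is regular with cyclic group $C_p$ of prime order, and that $E=q^*E'$. Then $q_*E=E'\otimes\bigoplus_{a=0}^{p-1}\lambda^a$ for a line bundle $\lambda$ whose Chern class $u$ satisfies $pu=0$. For $j\geq1$, the sum $\sum_aa^j$ is $-1$ modulo $p$ if $p-1$ divides $j$, and is $0$ otherwise. So, with $s_0$ denoting the rank,
\begin{equation}\label{2.6}
d_k(q,E)=-\sum_{1\leq j\leq k,\ (p-1)\mid j}\binom kj u^js_{k-j}(E').
\end{equation}
By Lucas' theorem, $p\nmid\binom kj$ exactly when each digit of $j$ in base $p$ is at most the corresponding digit of $k$. Also $j\equiv\sigma_p(j)$ modulo $p-1$. Hence some coefficient in (\ref{2.6}) is prime to $p$ if and only if $p\mid D_k$.

The following lemma is essentially the theorem of \cite{EK} (see also \cite{FM}). We include a proof.

\begin{lemma}\label{l2}
One has $D_k\,d_k(q,E)=0$.
\end{lemma}

\begin{proof}
It is enough to treat the universal case $X=\rB(\Sigma_n\wr U(N))$, localized at a prime $p$. We must show that $pd_k=0$, and that $d_k=0$ if $p\nmid D_k$. We may replace $\Sigma_n$ by a Sylow $p$-subgroup. Then $q$ is a disjoint union of towers of regular $C_p$-coverings. Since
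\[
d_k(q_1q_2,E)=d_k(q_1,q_{2*}E)+q_{1*}d_k(q_2,E),
\]
we are reduced to $X=\rB(C_p\wr U(N))$, with $N$ arbitrary.

The class $d_k$ vanishes on the $p$-fold covering $\rB U(N)^p$, so $pd_k=0$. As $\rB U(N)$ has only even cells, $H^*(X,\bZ)$ is the cohomology of $C_p$ with coefficients in the permutation module $H^*(\rB U(N),\bZ)^{\otimes p}$. It is thus a sum of copies of $\bZ$ and $\bZ/p$, and $d_k$ is detected modulo $p$. The mod $p$ cohomology of $X$ is detected on the subgroups $U(N)^p$ and $C_p\times U(N)$ \cite[Section 3]{Q}. On the second one, $d_k$ is given by (\ref{2.6}), which vanishes if $p\nmid D_k$.
\end{proof}

\begin{prop}\label{p2}
For any stable map $\tau:\Sigma^\infty B_+\to\Sigma^\infty M_+$ and any flat bundle $F$ over $M$,
\[
D_k\big(\hs_k(\tau^*[F])-\tau^*\hs_k(F)\big)=0 .
\]
\end{prop}

\begin{proof}
Let first $q:Y\to X$ be a finite covering of manifolds and $(E,\nabla)$ a bundle with connection over $Y$. The character $\widehat d_k=\hs_k(q_*E,q_*\nabla)-q_*\hs_k(E,\nabla)$ has zero curvature, so it lies in $H^{2k-1}(X,\bC/\bZ)$. It is natural, hence independent of $\nabla$ by homotopy invariance. It is therefore induced from a class on $\rB(\Sigma_n\wr U(N))$ with Bockstein $\pm d_k$. This space has no odd rational cohomology, so the Bockstein is injective. Lemma \ref{l2} gives $D_k\widehat d_k=0$.

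In general, let $Y$ be the classifying space of the discrete group $GL_N(\bC)$, with $N$ the rank of $F$. The pair $(\tau,F)$ defines a map $B\to\Omega^\infty\Sigma^\infty Y_+$. The difference under study is pulled back from a class $d$ on this space which is additive for the loop sum. By the Barratt-Priddy-Quillen-Segal theorem \cite{Se}, $\Omega^\infty\Sigma^\infty Y_+$ is the group completion of the monoid $\coprod_n\rB(\Sigma_n\wr GL_N(\bC))$, where $GL_N(\bC)$ is discrete. On this monoid, $d$ is the class $\widehat d_k$ of the tautological covering and flat bundle. Every homology class of the group completion is a sum of translates of classes from the monoid, and $d$ is invariant under translation. Hence $D_kd=0$.
\end{proof}

From (\ref{2.1}), (\ref{2.5}) and Proposition \ref{p2}, we obtain
\begin{equation}\label{2.7}
D_k\Big((-1)^k\Delta_k(F)-\hs_k(\delta_V\chi)\Big)=0 .
\end{equation}
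In particular, $(-1)^k\im\Delta_k(F)=\im\hs_k(\delta_V\chi)$.

\subsection{Results from algebraic $K$-theory}\label{s2.4}

For each prime $\ell$, fix a valuation ring $\cO_\ell\subset\Qb$ with residue field $\Fb_\ell$. It is henselian. We use the following known facts.

\medskip\noindent
(K1) For every prime $p$ and embedding $\Qb\subset\Qb_p$, one has $K(\Qb)^\wedge_p\simeq K(\Qb_p)^\wedge_p\simeq ku^\wedge_p$ \cite{Su}. For $p\neq\ell$, the map $K(\cO_\ell)\to K(\Fb_\ell)$ is an equivalence modulo $p$ \cite{Ga}. The positive $K$-groups of a finite field are finite \cite{Q2}.

\medskip\noindent
(K2) For a finite group $G$, $K_0(\bZ G)_\bQ$ is spanned by $[\bZ G]$ (Swan). For a cyclic group $C$ of order $m$ and $n>0$, one has $K_n(\bZ C)_\bQ=\bigoplus_{d\mid m}K_n(\bZ[\zeta_d])_\bQ$, with $\zeta_d$ a primitive $d$-th root of unity (see \cite{Ku}). By the theorems of Dirichlet and Borel \cite{Bo}, this group vanishes for even $n$, and for $n=2k-1$ it is detected by the maps $b_k\e_\lambda$, where $\lambda$ runs over the characters of $C$. Also $K_n(\Qb)_\bQ=0$ for even $n>0$.

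\medskip\noindent
(K3) Let $\Gamma\subset GL_N(\Qb)$ be finitely generated. It embeds in some $GL_{N'}(\bQ)$, so it satisfies the Farrell-Jones conjecture \cite{R}. By the rational computation of the source of the assembly map (\cite{Lu,Gr}; see \cite[Section 1]{LRRV}), $K_n(\bZ\Gamma)_\bQ$ is spanned by the products
\begin{equation}\label{2.8}
h\cdot z,\qquad h\in H_s(\Gamma_C,\bQ),\quad z\in K_r(\bZ C)_\bQ,\quad s+r=n,\quad r\geq-1 .
\end{equation}
Here $C\subset\Gamma$ is a finite cyclic subgroup, $\Gamma_C$ is its centralizer, and $h\cdot z$ is the image of the external product $\alpha(h)\times z$ under the multiplication map $\Gamma_C\times C\to\Gamma$. In particular, for finite $\Gamma$ and $n\geq0$, $K_n(\bZ\Gamma)_\bQ$ is spanned by classes induced from cyclic subgroups.

\section{Finite holonomy groups}\label{s3}

In this section $G$ is a finite group and $W$ is a virtual representation of $G$ over $\Qb$. We show in Section \ref{s3.1} that $\delta_W$ vanishes after completion at any prime. In Section \ref{s3.2} we combine this with duality to prove Theorem \ref{t3} for finite holonomy.

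\subsection{The defect after $p$-completion}\label{s3.1}

\begin{prop}\label{p3}
For every prime $p$, the composite $A(G)\xrightarrow{\delta_W}K(\Qb)\to K(\Qb)^\wedge_p$ is null.
\end{prop}

\begin{proof}
Write $KU_p$ for $p$-completed periodic complex $K$-theory. Since $A(G)$ is connective, (K1) identifies the homotopy classes of maps $A(G)\to K(\Qb)^\wedge_p$ with $KU_p^0(A(G))$. In this proof we regard $\e_W$ and $\delta_W$ as elements of this $\bZ_p$-module. We may assume that $W$ is an actual representation.

\smallskip
\emph{Step 1: $G$ is a $p$-group.} Choose a $G$-stable lattice in $W\otimes\Qb_p$, defined over the ring of integers $\cO$ of a finite extension of $\bQ_p$. Then $\e_W$ factors through $K(\cO)$. By \cite{HM}, the cofiber of the cyclotomic trace $K(\cO)^\wedge_p\to TC(\cO)^\wedge_p$ is an Eilenberg-MacLane spectrum in degree $-1$. Its $KU_p$-cohomology vanishes, since $KU\wedge H\bZ$ is rational. So the map $K(\cO)\to KU_p$ extends over $TC(\cO)^\wedge_p$. By naturality of the cyclotomic trace, $\e_W$ is pulled back from $KU_p^0(TC(\bS[G]))$.

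By \cite[Section 5]{BHM} (see also \cite[Section IV.3]{NS}), there is a square which is cartesian after $p$-completion,
\begin{equation}\label{3.1}
\begin{array}{ccc}
TC(\bS[G])&\longrightarrow&\Sigma\,\Sigma^\infty\big((\cL\rB G)_{hS^1}\big)_+\\[2pt]
\downarrow&&\downarrow\\[2pt]
\Sigma^\infty\cL\rB G_+&\xrightarrow{\ 1-\psi\ }&\Sigma^\infty\cL\rB G_+ .
\end{array}
\end{equation}
Here $\psi$ raises loops to the $p$-th power, and the left arrow composed with the cyclotomic trace is $\tr$.

Both $\cL\rB G$ and $(\cL\rB G)_{hS^1}$ are finite unions of classifying spaces of compact Lie groups. These groups are the centralizers $G_g$ and the quotients $(G_g\times\bR)/\langle(g^{-1},1)\rangle$. For a compact Lie group $H$, the theorem of Atiyah and Segal \cite{AS} shows that $KU^1(\rB H)=0$ and that $KU^0(\rB H)$ is torsion-free, being a completion of the torsion-free noetherian ring $R(H)$. Hence $KU_p^1(\rB H)=0$.

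It follows that $KU_p^0$ vanishes on the upper right corner of (\ref{3.1}), and $KU_p^1$ vanishes on the lower right corner. The Mayer-Vietoris sequence now gives $\e_W=\gamma\circ\tr$ for some $\gamma\in KU_p^0(\cL\rB G)$. The commutativity of (\ref{3.1}) gives $\gamma'\circ(1-\psi)\circ\tr=0$ for every $\gamma'\in KU^0_p(\cL\rB G)$. Thus $\e_W=\gamma\circ\psi^n\circ\tr$ for all $n$.

The space $\cL\rB G$ classifies the groupoid of $G$ acting on itself by conjugation, and $\psi$ sends the object $g$ to $g^p$. As $G$ is a $p$-group, $\psi^n\simeq c\circ\ev$ for large $n$, where $c$ is the inclusion of constant loops. So $\e_W=\gamma\circ c\circ t$. Since $t(1-\alpha t)=0$, we get $\delta_W=0$.

\smallskip
\emph{Step 2: $G$ is $p$-hyperelementary.} This means that $G=C\rtimes P$, with $P$ a $p$-group and $C$ cyclic of order prime to $p$. We argue by induction on $|C|$. Let $\ell$ be a prime dividing $|C|$, and let $C_\ell$ be the Sylow $\ell$-subgroup of $C$. Write $G=C_\ell\rtimes G'$, with projection $\phi:G\to G'$.

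A normal $\ell$-subgroup acts trivially on every simple $\Fb_\ell G$-module. So $\cO_\ell$-lattices in $W$ and in $\phi^*(W|_{G'})$ have reductions with the same composition factors. By (K1), $\delta_W=\delta_{W|G'}\circ\phi_*$, and this vanishes by induction.

\smallskip
\emph{Step 3: the general case.} By Dress' description \cite{Dr} of the idempotents of the Burnside ring localized at $p$, there are $a_H\in\bZ_{(p)}$, indexed by $p$-hyperelementary subgroups $H\subset G$, such that
\begin{equation}\label{3.2}
\sum_Ha_H\,\big|(G/H)^J\big|=1\quad\text{for every $p$-hyperelementary }J\subset G .
\end{equation}
Indeed, take the idempotent whose marks are $1$ on these subgroups and $0$ on all others. Let $\omega=\sum_Ha_H\,\ind_H\circ\res_H$, acting on $KU_p^0(A(G))$ by composition on the right.

We have $\e_W\circ\ind_H\circ\res_H=\e_{W\otimes\Qb[G/H]}$. By (\ref{3.2}) for cyclic $J$, the combination $\sum_H a_H\Qb[G/H]$ has the trivial character. So $\e_W\circ\omega=\e_W$.

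Next write $\e_W\alpha t=\gamma\circ\tr$, with $\gamma=\e_W\circ\alpha\circ\ev$. On $THH$, the functor $\ind_H$ induces the finite covering $q_H:\cL\rB H\to\cL\rB G$, and $\res_H$ induces its transfer, by a theorem of Schlichtkrull (see \cite[Corollary 1.5]{LM}). The projection formula gives
\[
\gamma\circ\tr\circ\omega=(\gamma\cdot\xi)\circ\tr,\qquad \xi=\sum_Ha_H\,q_{H*}(1)\in KU^0_p(\cL\rB G).
\]
Over the component $\rB G_g$, the fiber of $q_H$ is the $G_g$-set $(G/H)^g$. So $\xi$ is the class of a virtual permutation representation, whose character at $h\in G_g$ is $\sum_Ha_H|(G/H)^{\langle g,h\rangle}|$. If $h$ has $p$-power order, then $\langle g,h\rangle$ is $p$-hyperelementary, and this number is $1$. Restriction to a Sylow $p$-subgroup is injective on $KU_p^0(\rB G_g)$. Hence $\xi=1$, and $\e_W\alpha t\circ\omega=\e_W\alpha t$.

Combining these two computations with Step 2, we find
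\[
\delta_W=\delta_W\circ\omega=\sum_Ha_H\,\delta_{W|H}\circ\res_H=0.\qedhere
\]
\end{proof}

\subsection{Duality}\label{s3.2}

Let $\cD:A(G)\to A(G)$ be induced by the duality $\mathrm{Hom}_{\bS[G]}(-,\bS[G])$, where left and right modules are identified by $g\mapsto g^{-1}$. The last assertion of the next lemma is known (compare \cite{J}).

\begin{lemma}\label{l3}
One has $\iota\e_W=\e_W\cD$ and $t\cD=t$. Moreover, $\cD=-1$ on $(\pi_nA(G))_\bQ$ for $n>0$.
\end{lemma}

\begin{proof}
For a perfect module $\mathcal P$, the conjugate dual of $\mathcal P\otimes_{\bS[G]}W$ is naturally $\cD\mathcal P\otimes_{\bS[G]}\overline W{}^*$. Since $G$ is finite, $\overline W{}^*$ and $W$ have the same character. This proves the first identity.

A natural transformation $K\to THH$ on small stable $\infty$-categories is determined by the image of $[\bS]$ in $\pi_0THH(\bS)$ \cite[Section 10]{BGT}. So $\tr$ commutes with the canonical equivalences $K(\mathcal C)\simeq K(\mathcal C^{\rm op})$ and $THH(\mathcal C)\simeq THH(\mathcal C^{\rm op})$, and hence with duality. On the endomorphism ring of the module $\bS[G]$, duality is the anti-involution $g\mapsto g^{-1}$. It therefore acts on the cyclic bar construction $\cL\rB G$ by reversing the simplices and inverting the group elements. This map covers, through $\ev$, the analogous self-map of $\rB G$. The latter is the identity on $\pi_1$, so it is homotopic to the identity. Thus $t\cD=t$.

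Since $\cD$ commutes with induction, (K3) reduces the last assertion to cyclic groups. For a character $\lambda$, the first identity and (\ref{2.1}) give $b_k\e_\lambda\cD=b_k\iota\e_\lambda=-b_k\e_\lambda$. We conclude by (K2).
\end{proof}

\begin{prop}\label{p3b}
For every $y\in A(G)^0(B)$, one has $(1+\iota)\delta_Wy=0$ in $K(\Qb)^0(B)$.
\end{prop}

\begin{proof}
Put $x=(1+\cD)(1-\alpha t)y$. By Lemma \ref{l3}, $tx=0$ and
\[
(1+\iota)\delta_Wy=\e_Wx=\delta_Wx .
\]
The map $1-\alpha t$ vanishes on $(\pi_0A(G))_\bQ$ by (K2), and $1+\cD$ vanishes on the higher rational homotopy groups. So $mx=0$ for some integer $m\geq1$. Hence $x$ extends to a map $x':\Sigma^\infty B_+\wedge\bS/m\to A(G)$. Maps from $\Sigma^\infty B_+\wedge\bS/m$ to $K(\Qb)$ are detected in the completions $K(\Qb)^\wedge_p$ with $p\mid m$. By Proposition \ref{p3}, $\delta_Wx'=0$, and so $\delta_Wx=0$.
\end{proof}

\section{Linear groups and a Riemann-Roch formula}\label{s4}

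We now pass to arbitrary holonomy. Sections \ref{s4.1} and \ref{s4.2} deal with representations over $\Qb$, first rationally and then integrally. Section \ref{s4.3} reduces complex representations to this case. Theorems \ref{t1} and \ref{t2} are proved in Sections \ref{s4.4} and \ref{s4.5}.

\subsection{A rational computation}\label{s4.1}

\begin{prop}\label{p4}
Let $\Gamma\subset GL_N(\Qb)$ be finitely generated, and let $y\in(\pi_nA(\Gamma))_\bQ$. There are finitely many finite cyclic subgroups $C_j\subset\Gamma$ and elements $z_j\in K_n(\bZ C_j)_\bQ$ such that, for every virtual representation $U$ of $\Gamma$ over $\Qb$,
\begin{equation}\label{4.1}
\delta_Uy=\sum_j\e_{U|C_j}z_j\quad\text{in }K_n(\Qb)_\bQ .
\end{equation}
\end{prop}

\begin{proof}
We may assume that $U$ is an actual representation and, by (K3), that $y=h\cdot z$ as in (\ref{2.8}). If $r=0$, then $z$ is a multiple of $[\bZ C]$. So $y$ lies in the image of $\alpha$, and $\delta_Uy=0$.

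Suppose that $r\neq0$. Rationally, $t$ is the Dennis trace followed by the projection $HH_*(\bQ\Gamma)\to H_*(\Gamma,\bQ)$. This map is also defined in negative degrees, and it is compatible with external products. Since $t(z)\in H_r(C,\bQ)=0$, we get $ty=0$ and $\delta_Uy=\e_Uy$. If $s=0$, then $y$ is induced from $C$, and $\e_Uy$ has the form (\ref{4.1}).

If $s>0$, decompose $U$, as a representation of $\Gamma_C\times C$, into a sum $\bigoplus_\lambda U_\lambda\otimes\lambda$ over the characters of $C$. Then
\[
\e_Uy=\sum_\lambda\e_{U_\lambda}(\alpha h)\cdot\e_\lambda(z),\qquad \e_{U_\lambda}(\alpha h)\in K_s(\Qb)_\bQ,\quad \e_\lambda(z)\in K_r(\Qb)_\bQ .
\]
This vanishes for $r=-1$, since $K_{-1}(\Qb)=0$. For $r>0$, one of $s$, $r$, $s+r$ is even and positive, so it vanishes by (K2).
\end{proof}

\subsection{A proof of Theorem \ref{t3}}\label{s4.2}

\begin{lemma}\label{l4}
Let $x\in K(\cO_\ell)^0(B)$ have zero image in $K(\Fb_\ell)^0(B)$ and torsion image in $K(\Qb)^0(B)$. Then $x$ is killed by a power of $\ell$.
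\end{lemma}

\begin{proof}
Let $E$ be the fiber of $K(\cO_\ell)\to K(\Fb_\ell)$, and lift $x$ to $x'\in E^0(B)$. We claim that both maps
\[
(\pi_nE)_\bQ\to K_n(\cO_\ell)_\bQ\to K_n(\Qb)_\bQ
\]
are injective. For the first, the positive $K$-groups of $\Fb_\ell$ are torsion, and $K_0(\cO_\ell)=K_0(\Fb_\ell)$. For the second, write $\cO_\ell$ as a union of discrete valuation rings with finite residue fields and use their localization sequences. This proves the claim, so $x'$ is torsion. By (K1), $E^0(B)[1/\ell]$ is a $\bQ$-vector space. Hence $x'$ is killed by a power of $\ell$.
\end{proof}

\begin{prop}\label{p4b}
Let $V$ be a representation over $\Qb$ of a finitely generated group $\Gamma$, and let $y\in A(\Gamma)^0(B)$. For all but finitely many primes $\ell$, there are a finite quotient $\phi:\Gamma\to G$ and a virtual representation $W$ of $G$ over $\Qb$ such that $\delta_Vy-\delta_W\phi_*y$ is killed by a power of $\ell$. Consequently,
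\begin{equation}\label{4.2}
(1+\iota)\delta_Vy=0\quad\text{in }K(\Qb)^0(B).
\end{equation}
\end{prop}

\begin{proof}
By naturality, we may replace $\Gamma$ by its image in $GL_N(\Qb)$. Apply Proposition \ref{p4} to the images under $y_*$ of a homogeneous basis of $H_*(B,\bQ)$. This gives finitely many finite cyclic subgroups $C_j$ with the following property: if a virtual representation $U$ restricts to zero on every $C_j$, then $\delta_Uy$ is torsion.

Let $\ell$ be a prime dividing no $|C_j|$ and such that $\Gamma\subset GL_N(\cO_\ell)$. Only finitely many primes are excluded. The image $G$ of $\Gamma$ in $GL_N(\Fb_\ell)$ is finite. By Brauer's theorem \cite[Chapter 16]{Sr}, there are $\cO_\ell G$-lattices $W^+$, $W^-$ such that the reduction of $W=W^+-W^-$ equals $\Fb_\ell^N$ in the Grothendieck group of $\Fb_\ell G$-modules.

Put $U=\cO_\ell^N-\phi^*W$ and $x=\delta_Uy\in K(\cO_\ell)^0(B)$. The reduction of $U$ is zero, so $x$ maps to zero in $K(\Fb_\ell)^0(B)$. Reduction is injective on the representation ring of a group of order prime to $\ell$. Hence $U\otimes\Qb$ restricts to zero on every $C_j$, and the image of $x$ in $K(\Qb)^0(B)$ is torsion. The first assertion now follows from Lemma \ref{l4}.

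Together with Proposition \ref{p3b}, it shows that $(1+\iota)\delta_Vy$ is killed by a power of $\ell$. Using two different primes $\ell$, we get (\ref{4.2}).
\end{proof}

Take $\Gamma=\pi_1M$ and $y=\chi$ in (\ref{4.2}), and use (\ref{2.5}). The involution of $K(\Qb)$ induced by $V\mapsto V^*$ commutes with $\iota$ and with $\tau^*$. Applying it gives (\ref{1.5}). This proves Theorem \ref{t3}.

\subsection{Deformation of the holonomy}\label{s4.3}

\begin{prop}\label{p4c}
Let $V$ be a complex representation of a finitely generated group $\Gamma$. There is a representation $V_0$ of $\Gamma$ over $\Qb$, of the same rank, such that for all $k\geq1$ and $y\in A(\Gamma)^0(B)$,
\begin{equation}\label{4.3}
\hs_k(\delta_Vy)=\hs_k(\delta_{V_0}y).
\end{equation}
\end{prop}

\begin{proof}
Let $R\subset\bC$ be the $\Qb$-algebra generated by the matrix entries of $V$. It is a finitely generated domain. So the set $\mathcal X$ of $\Qb$-algebra homomorphisms $\rho:R\to\bC$ is an irreducible complex affine variety. It contains the inclusion and, by the Nullstellensatz, points with values in $\Qb$. Let $V_R$ be $V$ regarded as a representation over $R$, and put $x=\delta_{V_R}y\in K(R)^0(B)$. It suffices to show that $\hs_k(\rho_*x)$ is independent of $\rho\in\mathcal X$.

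Let $k\geq2$. Every component of $\Omega^\infty K(R)$ is a translate of $\rB GL(R)^+$. Every homology class of the latter is carried by a manifold with a local system of free $R$-modules. Any two points of $\mathcal X$ are joined by a piecewise smooth path, which yields a piecewise smooth family of flat bundles over this manifold. By the variation formula \cite[Proposition 2.9]{CS}, the derivative of $\hs_k$ along the family is a multiple of $\mathrm{Tr}[\dot\nabla(\nabla^2)^{k-1}]=0$. This proves the claim for $k\geq2$.

Let $k=1$. On a loop in $B$, the class $x$ determines an element of $K_1(R)$, with determinant $u\in R^\times$. The value of $\hs_1(\rho_*x)$ on this loop is $\pm(2\pi\sqrt{-1})^{-1}\log\rho(u)$. By (\ref{2.2}) and (\ref{4.2}), $\rho(u)$ is real whenever $\rho$ takes values in $\Qb$. But a nonconstant regular function on an irreducible variety over $\Qb$ takes all but finitely many values in $\Qb$. Hence $u\in\Qb$, and $\rho(u)$ is independent of $\rho$.
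\end{proof}

\subsection{A proof of Theorem \ref{t1}}\label{s4.4}

Let $V$ be the holonomy representation of $F^*$. By (\ref{4.3}), (\ref{2.2}) and (\ref{4.2}),
\[
2\re\hs_k(\delta_V\chi)=\hs_k\big((1+\iota)\delta_{V_0}\chi\big)=0 .
\]
Since $D_k$ is even, (\ref{1.4}) follows from (\ref{2.7}).

To prove optimality, let $p$ be a prime dividing $D_k$, and let $L=S^{2k+1}/C_p$ be a lens space. Take for $\pi$ the covering $S^{2k+1}\times L\to L\times L$. Let $F$ be pulled back from a nontrivial flat line bundle over the second factor of the base, with Chern class $v$. All the bundles in (\ref{1.1}) are unitary, so $\Delta_k(F)$ is real. Up to sign, its Bockstein is (\ref{2.6}) with $s_{k-j}(E')=v^{k-j}$. The classes $u^jv^{k-j}$ are linearly independent in $H^{2k}(L\times L,\bF_p)$, and some coefficient is prime to $p$. So any integer which kills $\re\Delta_k(F)$ is divisible by $p$. As $D_k$ is square-free, Theorem \ref{t1} is proved.

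\subsection{A proof of Theorem \ref{t2}}\label{s4.5}

By (\ref{2.7}) and (\ref{4.3}), we can change $F$, without changing its rank or $\im\Delta_k(F)$, so that the holonomy $V$ of $F^*$ is defined over $\Qb$. Let $\Gamma\subset GL_N(\Qb)$ be its image, and let $c\in H_{2k-1}(B,\bZ)$. Apply Proposition \ref{p4} to $y=\chi_*c$. For any representation $U$ of $\Gamma$ over $\Qb$, denote by $F_U$ the complex flat bundle dual to $f^*U$. By (\ref{2.2}) and (\ref{2.7}),
\begin{equation}\label{4.4}
(-1)^k\langle\im\Delta_k(F_U),c\rangle=\sum_jb_k(\e_{U|C_j}z_j).
\end{equation}

i) Each $U|_{C_j}$ is a sum of characters, and each character factors through a ring $\bZ[\zeta]$. So the right side of (\ref{4.4}) lies in $\Lambda_k$.

Conversely, by (K2), any element of $\Lambda_k$ can be written as $b_k(\e_\lambda z)$, with $\lambda$ a character of a finite cyclic group $C$ and $z\in K_{2k-1}(\bZ C)_\bQ$. Let $L$ be a lens space of dimension greater than $2k+1$ with fundamental group $C$. For Waldhausen's spectrum $A(L)$, we have $(\pi_{2k-1}A(L))_\bQ=K_{2k-1}(\bZ C)_\bQ$.

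By \cite[Theorem 2.2.1]{W}, the zero component of $\Omega^\infty A(L)$ is the plus construction of the colimit, over $m$ and $d$, of the classifying spaces of the monoids of self-equivalences of the retractive spaces $L\vee\bigvee_mS^d$. A nonzero multiple of the Hurewicz image of $z$ is therefore carried by a class $c$ in a finite complex $B$ mapping to one of these classifying spaces. This gives a fibration $M\to B$ with fiber $L\vee\bigvee_mS^d$, and a fiberwise retraction onto $B\times L$. Its class $\chi$ is the sum of the tautological relative class and the constant class of $L$. So $\chi_*c$ is a nonzero integer multiple of $z$. Since $tz\in H_{2k-1}(C,\bQ)=0$, the period of $\im\Delta_k(F_\lambda)$ on $c$ is a nonzero integer multiple of $b_k(\e_\lambda z)$.

ii) Let $n=\dim Z$. Poincar\'e duality gives isomorphisms of flat bundles
\[
H^{n-i}(Z,\overline F{}^*|_Z)\cong\overline{H^i(Z,F|_Z)}{}^*\otimes o,
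\]
where $o$ is a flat line bundle with holonomy in $\{\pm1\}$. Tensoring with $o$ does not change $\im\hs_k$, as one sees on a double covering. Since $n$ is even, (\ref{2.1}) gives $\im\Delta_k(\overline F{}^*)=-\im\Delta_k(F)$. On the other hand, $V$ and $\overline V{}^*$ are isomorphic on every finite subgroup. So (\ref{4.4}) gives $\im\Delta_k(\overline F{}^*)=\im\Delta_k(F)$. Hence $\im\Delta_k(F)=0$.

iii) For a bundle of compact topological manifolds, $\chi$ factors through the assembly map $\rB\Gamma_+\wedge A(\{1\})\to A(\Gamma)$, by \cite{DWW} or \cite[Corollary 3.7]{RS}. Thus $\chi_*c$ is a sum of products (\ref{2.8}) with $C$ trivial. The proof of Proposition \ref{p4} then shows that all the $C_j$ in (\ref{4.4}) can be taken trivial. So the right side of (\ref{4.4}) is proportional to the rank of $U$. This completes the proof of Theorem \ref{t2}.

\begin{Rem}\label{r4}
Let $C=\langle g\rangle$ have order $5$. The element $u=g+g^{-1}-1$ is a unit of $\bZ C$, with inverse $g^2+g^{-2}-1$. Let $L=S^3/C$, and let $M\to S^1$ be the mapping torus of the self-equivalence of $L\vee S^4$ which fixes $L$ and acts by $u$ on the sphere. Then $\chi$ takes the value $u\in\pi_1A(C)=K_1(\bZ C)$ on the circle. The element $t(u)\in\pi_1^s(\rB C_+)=\bZ/2\oplus C$ is zero, because $u$ has augmentation $1$ and is fixed by $g\mapsto g^{-1}$. For the character $V$ with $g\mapsto e^{2\pi\sqrt{-1}/5}$, we obtain
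\[
\delta_V(u)=\frac{\sqrt5-3}{2}\in\Qb^\times=K_1(\Qb).
\]
This number is negative and is not a root of unity. So $\hs_1(\delta_V\chi)$ has real part $1/2$ and nonzero imaginary part. In particular, the factor $1+\iota$ in (\ref{1.5}) cannot be dropped, even rationally.
\end{Rem}

\end{document}
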